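\documentclass[a4paper,10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb,a4wide}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newenvironment{proofof}[1]{\smallskip\noindent\textbf{Proof of #1.}\ }{\hfill$\square$\par\smallskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title{A Train of Droplets beyond the Breaking Time:\\
  the Mixture Limit of $1$D Euler Equations,\\ Uniformly in the Mach Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  \noindent
  A piston sends a long pulse of small amplitude into a gas containing a train of liquid droplets with independent, identically distributed masses. Both fluids are inviscid and obey the 1D isentropic Euler equations. The averaged mixture model predicts that a shock forms. We prove that, with probability tending to $1$, the true solution stays Lipschitz up to any multiple of the predicted breaking time, and that it is uniformly approximated by the solution to a Korteweg--de Vries--Burgers equation with explicit coefficients. Random masses lead to the viscous Burgers equation, although no energy is dissipated; equal masses lead to the Korteweg--de Vries equation. The result is uniform in the Mach number of the liquid and includes incompressible droplets.
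\end{abstract}

\section{Introduction}

The subject of this paper is the passage from the flow of two immiscible inviscid fluids to the flow of their mixture, together with the incompressible limit in one of the two. For a single fluid and regular solutions, the latter limit is classical, see~\cite{KM,MS}. In one space dimension, Colombo, Guerra and Schleper~\cite{CG,CG2,CGS} established it for all times and for $\mathbf{BV}$ entropy solutions, in the case of \emph{one} liquid droplet surrounded by a gas: the droplet becomes a rigid body. The Glimm functional in~\cite{CG} gives a lower weight to the waves that leave the droplet than to those that approach it. This device is no longer available with two droplets, let alone with the very many that make up a two--phase flow.

Consider then a fine alternation of gas and liquid. In the Lagrangian coordinate $z$, the pressure $p$ and the speed $v$ solve
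\begin{equation}
  \label{eq:micro}
  \partial_t \T(z,p) - \partial_z v = 0 \,, \qquad \partial_t v + \partial_z p = 0 \,,
\end{equation}
where the specific volume $\T(z,p)$ switches between the laws of the two fluids. If $p$ and $v$ vary slowly, a formal average in $z$ gives the mixture model
\begin{equation}
  \label{eq:macro}
  \partial_t \langle \T \rangle (p) - \partial_z v = 0 \,, \qquad \partial_t v + \partial_z p = 0 \,,
\end{equation}
whose sound speed is given by Wood's formula~\cite{Wood}. For viscous fluids, averaged models have been derived rigorously, see~\cite{BH,Serre}. In the inviscid case, the main question is what happens to~\eqref{eq:micro} once the solution to~\eqref{eq:macro} develops a shock.

Two different answers have been proposed. For periodic media, the computations and formal expansions of LeVeque and Yong~\cite{LY}, see also~\cite{KL}, show solitary waves in place of shocks. For random media, the \emph{linear} theory initiated by O'Doherty and Anstey~\cite{ODA} and proved in~\cite{BPW,CF,FGPS} shows that the front of a pulse spreads diffusively. On this basis, Fouque, Garnier and Nachbin~\cite{FGN} obtained a viscous Burgers equation for the front of a weakly nonlinear shallow water wave, by an asymptotic analysis. Rigorous long wave limits are available for lattices, in the periodic case~\cite{GMWZ} and for a special class of nearly transparent random ones~\cite{MW}. To our knowledge, neither the viscous limit nor the persistence of regularity past the breaking time has been proved for the quasilinear system~\eqref{eq:micro}.

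The obstacle is that the energy lost by the front is not destroyed. It is stored in a long train of multiply scattered waves, the \emph{coda}, which in the energy norm is as large as the front. The coda cannot be treated as an error term, and a shock would form in it if it refocused at any place or time.

Here, we prove both predictions, and the whole transition between them, in a single theorem. The two fluids have a contrast of order one and the liquid may be incompressible. The key step is to show that the linear coda is small in the \emph{sup norm over all space and time}. This follows from the asymptotic independence of four frequencies, through van der Corput's inequality. The diffusion approximation for the propagators and the computation of their mean follow the ideas in~\cite{CF,FGPS}. The nonlinear estimates use time derivatives only, so that they are insensitive to the interfaces and to the Mach number.

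\smallskip

Section~\ref{sec:Model} introduces the model, Section~\ref{sec:Main} contains the statements, and the proofs are collected in Section~\ref{sec:TD}.

\section{A Train of Droplets}
\label{sec:Model}

The fluids fill the half line $z \geq 0$, which we divide into cells $[n,n+1]$ of unit mass. The $n$--th cell contains a droplet of mass $m_n$, the rest being gas:
\[
  \mathcal{L} = \bigcup_{n \geq 0} \left]n+1-m_n, n+1\right[ \,, \qquad \mathcal{G} = \R^+ \setminus \mathcal{L} \,.
\]
We fix $0 < \alpha \leq m_* < 1$. The $m_n$ are independent and identically distributed in $[0,m_*]$, with mean $\alpha$ and variance $\sigma^2 \geq 0$. The periodic train is the case $\sigma = 0$.

We fix a reference pressure $\bar p$ and scale the law of the liquid with its Mach number $\kappa \in [0,1]$ as in~\cite{CG}:
\begin{equation}
  \label{eq:system}
  \begin{cases}
    \partial_t \T_\kappa(z,p) - \partial_z v = 0 \\
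    \partial_t v + \partial_z p = 0 \,,
  \end{cases}
  \qquad
  \T_\kappa(z,p) =
  \begin{cases}
    \T\left(\bar p + \kappa^2 (p-\bar p)\right) & z \in \mathcal{L} \\
    \T_g(p) & z \in \mathcal{G} \,.
  \end{cases}
\end{equation}
The equations hold across the interfaces, so that $p$ and $v$ have no jump there. For $\kappa=0$, each droplet has a single speed $v_n(t)$, the pressure is affine in it, and $m_n \dot v_n$ is the difference between the pressures at its two sides. Thus, \eqref{eq:system} with $\kappa = 0$ is the limit system of~\cite{CG}, written for infinitely many droplets.

The Lagrangian sound speed $c$ of the mixture, its nonlinearity $\beta$ and the contrast $\varrho$ are
\begin{equation}
  \label{eq:coeff}
  \begin{aligned}
    c^{-2} & = -(1-\alpha)\, \T_g'(\bar p) - \alpha \, \kappa^2\, \T'(\bar p) \,, \\
    \beta & = \tfrac12 \, c^2 \left((1-\alpha)\, \T_g''(\bar p) + \alpha \, \kappa^4\, \T''(\bar p)\right) , \\
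    \varrho & = c^2 \left(\kappa^2 \, \T'(\bar p) - \T_g'(\bar p)\right) .
  \end{aligned}
\end{equation}
We also need the local coefficients and the random phase
\begin{equation}
  \label{eq:local}
  a(z) = -c^2 \, \partial_p \T_\kappa(z,\bar p) \,, \qquad
  b(z) = c^2 \, \partial^2_p \T_\kappa(z,\bar p) \,, \qquad
  \Theta(z) = \int_0^z \frac{1+a(z')}{2} \dd z' \,.
\end{equation}
Note that $a = 1+\alpha\varrho$ in $\mathcal{G}$ and $a = 1-(1-\alpha)\varrho$ in $\mathcal{L}$. The integrals of $a$ and $b$ over a cell have means $1$ and $2\beta$.

The fluids are initially at rest and a piston at $z=0$ generates a pulse:
\begin{equation}
  \label{eq:data}
  (p,v)(0,z) = (\bar p, 0) \,, \qquad
  v(t,0) = \frac{\mu}{c} \, h(\eps\, c\, t) \,, \qquad
  h \in \mathbf{C}^\infty_c(\left]0,+\infty\right[) \,.
\end{equation}
The pulse spans about $1/\eps$ cells and has amplitude $\mu$. In the mixture model~\eqref{eq:macro} it is a simple wave which, to leading order in $\mu$, breaks at time
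\begin{equation}
  \label{eq:break}
  t_* = \frac{1}{\eps \, \mu \, c\, \beta \, \max h'} \,.
\end{equation}
In each cell, steepening changes the pulse by a relative amount of order $\eps\mu$, scattering by $\eps^2\sigma^2$ and dispersion by $\eps^3$. The critical amplitude, which we adopt from now on, is therefore
\begin{equation}
  \label{eq:mu}
  \mu = \eps \, (\sigma^2 + \eps) \,.
\end{equation}

\section{Main Result}
\label{sec:Main}

We assume the following on the two fluids.
\begin{description}
\item[(P):] $\T$ and $\T_g$ are positive, of class $\mathbf{C}^\infty$ and have negative first and positive second derivatives on an open interval $\mathcal{I}$ containing $\bar p$. Moreover, $|\T'(\bar p)| < |\T_g'(\bar p)|$.
\end{description}
Any two $\gamma$--laws with different compressibilities at $\bar p$ are admissible, the stiffer one being the liquid. Under \textbf{(P)}, $c$, $\beta$ and $\varrho$ lie between two positive constants for $\kappa \in [0,1]$.

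\begin{definition}
  \label{def:sol}
  Fix $T>0$. A \emph{weak entropy solution} to~\eqref{eq:system}--\eqref{eq:data} is a bounded map $(p,v) \in \mathbf{C}^0([0,T]; \mathbf{L}^1_{\rm loc}) \cap \mathbf{L}^\infty([0,T]; \mathbf{BV}_{\rm loc})$, with $p$ in a compact subset of $\mathcal{I}$, that attains the data~\eqref{eq:data} and satisfies, in the sense of distributions, both~\eqref{eq:system} and
  \[
    \partial_t \left(\frac{v^2}{2} - \int_{\bar p}^p (q-\bar p) \, \partial_p \T_\kappa(z,q) \dd q\right) + \partial_z \big((p-\bar p) \, v\big) \leq 0 \,.
  \]
  It is a \emph{strong solution} if it is also Lipschitz continuous on $[0,T] \times \R^+$.
\end{definition}

Let now $\eps \to 0$. Both $\kappa \in [0,1]$ and the law of the $m_n$ may depend on $\eps$ in an arbitrary way. Up to subsequences,
\begin{equation}
  \label{eq:regime}
  \kappa \to \kappa_o \in [0,1] \qquad \mbox{and} \qquad \frac{\sigma^2}{\sigma^2+\eps} \to \zeta \in [0,1] \,.
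\end{equation}
Call $\beta_o, \varrho_o$ the values of $\beta, \varrho$ at $\kappa_o$. The limit equation is
\begin{equation}
  \label{eq:KdVB}
  \begin{cases}
    \partial_Z U = \nu \, \partial_y^2 U + \delta \, \partial_y^3 U + \beta_o \, U \, \partial_y U \\
    U(0,y) = h(y) \,,
  \end{cases}
  \qquad
  \nu = \zeta\, \frac{\varrho_o^2}{8} \,, \quad
  \delta = (1-\zeta) \, \frac{\varrho_o^2 \, \alpha^2 (1-\alpha)^2}{24} \,.
\end{equation}
Since $\nu \geq 0$ and $(\nu,\delta) \neq (0,0)$, it is classical that~\eqref{eq:KdVB} has a unique solution for all $Z \geq 0$, smooth in $Z$ with values in the Schwartz space $\mathcal{S}(\R)$. See~\cite{Kato} for $\nu=0$; for $\nu>0$, see~\cite{ABS}, the decay in $y$ following from weighted energy estimates.

\begin{theorem}
  \label{thm:main}
  Let \textbf{\upshape(P)}, \eqref{eq:mu} and~\eqref{eq:regime} hold. Fix $h$ as in~\eqref{eq:data} and $L>0$. There exists a constant $C$ such that, for every $\eta>0$, the following hold with probability tending to $1$ as $\eps \to 0$.
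  \begin{enumerate}
  \item Problem~\eqref{eq:system}--\eqref{eq:data} admits a strong solution $(p,v)$ for $0 \leq t \leq L/(\eps\mu)$, with Lipschitz constant at most $C\eps\mu$. Every weak entropy solution coincides with it on this time interval.
  \item For all $t,z \in [0, L/(\eps\mu)]$, setting $Z = \eps\mu z$ and $y = \eps\left(c\,t - \Theta(z)\right)$,
    \begin{equation}
      \label{eq:main}
      \left|\frac{p(t,z)-\bar p}{\mu} - U(Z,y)\right| + \left|\frac{c \, v(t,z)}{\mu} - U(Z,y)\right| \leq \eta \,.
    \end{equation}
  \end{enumerate}
\end{theorem}

Since $L$ is arbitrary, the ratio between the life span of the strong solution and the breaking time~\eqref{eq:break} tends to $+\infty$ in probability. No relation between $\kappa$ and $\eps$ is required, so that the incompressible limit and the mixture limit commute.

For a fixed law with $\sigma>0$, we have $\zeta = 1$ and~\eqref{eq:KdVB} is the viscous Burgers equation. For equal droplets, $\zeta=0$ and it is the Korteweg--de Vries equation. Both terms are present when $\sigma^2$ is of order $\eps$. The profile $U$ is deterministic, and the realization of the train enters~\eqref{eq:main} only through the phase: $\eps(\Theta(z)-z)$ converges in law, as a function of $Z$, to a Brownian motion with variance $2\nu Z$.

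The viscosity $\nu$ corresponds to no dissipation. A strong solution keeps all the work done by the piston which, by~\eqref{eq:main} at $z=0$, tends to $\int h^2 \dd y$ in units of $\mu^2/(\eps c^2)$. In the same units, the front carries the energy
\[
  \int_\R U^2(Z,y) \dd y = \int_\R h^2 \dd y - 2\nu \int_0^Z \!\! \int_\R (\partial_y U)^2 \dd y \dd Z' \,.
\]
The difference is in the coda, whose amplitude is $o(\mu)$.

Strong solutions to~\eqref{eq:system} also solve the full Euler equations, with the entropy frozen in each phase. Hence, for $\kappa=1$, the existence and convergence statements apply also to a single ideal gas whose entropy takes two values.

We now pass to amplitudes above the critical one. There, disorder selects the entropy solution to the weakly nonlinear form of~\eqref{eq:macro}.

\begin{corollary}
  \label{cor:entropy}
  Let \textbf{\upshape(P)} hold. Fix $\kappa \in [0,1]$ and a law with $\sigma>0$. There exists $\lambda = \lambda(\eps) \to +\infty$ with the following property. Replace $h$ by $\lambda h$ in~\eqref{eq:data}. Then, for every $L$, with probability tending to $1$ there is a strong solution for $t \leq L/(\lambda\eps\mu)$. Moreover, $(p-\bar p)/(\lambda\mu)$, as a function of $Z = \lambda\eps\mu z$ and $y = \eps(ct-\Theta(z))$, converges in probability in $\mathbf{L}^1_{\rm loc}(\left]0,+\infty\right[\times\R)$ to the entropy solution to
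  \[
    \partial_Z u = \beta \, \partial_y (u^2/2) \,, \qquad u(0,y) = h(y) \,.
  \]
\end{corollary}

For equal droplets, the same procedure leads instead to the zero dispersion limit of the Korteweg--de Vries equation, which is known to differ from the entropy solution after the breaking time~\cite{LL}. The behavior of a mixture past this time thus depends on the arrangement of the phases, and not only on their mass fractions.

Our results are confined to the weakly nonlinear regime, and Corollary~\ref{cor:entropy} gives no rate for $\lambda$. Whether~\eqref{eq:macro} describes shocks of a fixed amplitude in a random train is not settled here.

\section{Technical Details}
\label{sec:TD}

Below, $C$ and the symbol $O(\cdot)$ never depend on $\eps$, on $\kappa$, on the law of the $m_n$ or on their values. Unless otherwise stated, $\kappa > 0$; the case $\kappa=0$ is recovered at the end by compactness. We assume that $\eps$ is small and set $\xi_n = \alpha - m_n$, so that
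\begin{equation}
  \label{eq:Theta}
  \E\, \xi_n = 0 \,, \qquad \E\, \xi_n^2 = \sigma^2 \,, \qquad \Theta(n+1) - \Theta(n) = 1 + \varrho \, \xi_n / 2 \,.
\end{equation}

\paragraph{Scaled Variables.} Let $x = \eps z$, $s = \eps c t$, $p = \bar p + \mu Q$ and $v = \mu V / c$. We view $a$ and $b$ as functions of $x$ and set $\theta(x) = \eps \, \Theta(x/\eps)$, so that $1/2 \leq \theta' \leq C$. Problem~\eqref{eq:system}--\eqref{eq:data} becomes
\begin{equation}
  \label{eq:scaled}
  A(x,\mu Q) \, Q_s + V_x = 0 \,, \qquad V_s + Q_x = 0 \,, \qquad V(s,0) = h(s) \,,
\end{equation}
with $Q=V=0$ for $s \leq 0$, where $A(x,q) = -c^2 \partial_p\T_\kappa(x/\eps, \bar p+q)$. For $|q| \leq 1/C$,
\begin{equation}
  \label{eq:A}
  a/2 \leq A \leq 2a \leq C \,, \qquad
  |\partial_q A| + |\partial_q^2 A| \leq C a \,, \qquad
  A = a - b\,q + O(a \, q^2) \,.
\end{equation}
In particular, $|b| \leq Ca$. We have to reach the time $s = S/\mu$, where $S = L \max_\kappa c$.

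Each cell contains a mass at least $1-m_*$ of gas, where $a \geq 1$. This has two consequences. First, the travel time $\int_0^x \sqrt a$ is at least $(x-\eps)/C$. By finite propagation speed, we can fix $\Lambda \geq L$ such that a Lipschitz solution to~\eqref{eq:scaled} vanishes for $s \leq S/\mu$ and $x \geq \ell-1$, where $\ell = \Lambda/\mu$. From now on $x \in [0,\ell]$ and
\[
  \norm{(Q,V)}^2 = \int_0^\ell (a \, Q^2 + V^2) \dd x \,.
\]
Second, $\int_I a \geq r/C$ for every interval $I$ of length $r \geq 4\eps$. Comparing a function $\phi$ with its $a$--weighted mean over $I$, we get
\begin{equation}
  \label{eq:sobolev}
  \sup |\phi|^2 \leq \frac{C}{r} \int_0^\ell a \, \phi^2 \dd x + C \, r \int_0^\ell \phi_x^2 \dd x
  \qquad \mbox{ for all } r \in [4\eps, 1] \,.
\end{equation}
To a profile $g = g(Z,y)$ we associate the traveling front
\[
  [g](s,x) = g\left(\mu x, s - \theta(x)\right) ,
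\]
and we note that $\partial_s [g] = [\partial_y g]$.

\paragraph{The Linear Problem.} Given real valued $h \in \mathcal{S}(\R)$ and $g \in \mathbf{C}^1([0,\Lambda]; \mathcal{S}(\R))$, consider for $s \in \R$
\begin{equation}
  \label{eq:linear}
  \begin{cases}
    a \, Q_s + V_x = \mu \, b \, [g] \\
    V_s + Q_x = 0 \,,
  \end{cases}
  \qquad
  \begin{array}{l}
    V(s,0) = h(s) \,, \quad Q(s,\ell) = V(s,\ell) \,, \\
    \norm{(Q,V)(s)} \to 0 \ \mbox{ as } s \to -\infty \,.
  \end{array}
\end{equation}
Denote $N_k = \max_{j \leq k} \sup_{Z,y} \, (1+y^2) \left(|h^{(j)}(y)| + |\partial_y^j g(Z,y)|\right)$.

\begin{lemma}
  \label{lem:energy}
  Problem~\eqref{eq:linear} has a unique solution. For all $k \geq 0$,
  \[
    \sup_s \norm{\partial_s^k (Q,V)} \leq C N_{k+1} \,, \qquad \sup_{s,x} |\partial_s^k (Q,V)| \leq C N_{k+2} \,.
  \]
  If $h$ vanishes for $s \leq 0$, then $\norm{\partial_s^k (Q,V)(s)} \leq C \mu N_k$ for $s \leq 0$.
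\end{lemma}

\begin{proof}
  When $h=g=0$, we have $\frac12 \frac{\rm d}{{\rm d}s} \norm{(Q,V)}^2 = -V^2(s,\ell)$, and the system generates a contraction semigroup. Let $\varphi(x) = \max\{1 - \int_0^x a, 0\}$, which is supported in $[0,C]$. Replacing $V$ by $V - h\varphi$ makes the boundary conditions homogeneous and adds to the two equations the sources
  \begin{equation}
    \label{eq:lift}
    a \, h \, \mathbf{1}_{\{\varphi>0\}} \qquad \mbox{ and } \qquad - h' \varphi \,.
  \end{equation}
  Since $\theta' \geq 1/2$, the $\mathbf{L}^2$ norm of $[g](s,\cdot)$ is at most $C N_0 (1+D)^{-3/2}$, where $D$ is the distance from $s$ to $[0,\theta(\ell)]$. Its integral is thus at most $C N_0/\mu$ over $\R$, and at most $C N_0$ over $s \leq 0$. As $|b| \leq Ca$, Duhamel's formula gives the solution and the bounds on its norm for $k=0$. The derivatives in $s$ solve the same problem with differentiated data. The sup bound follows from~\eqref{eq:sobolev} with $r=1$, the derivatives in $x$ being given by the equations.
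\end{proof}

The next statement is the core of the proof. Note that the supremum in it is taken over all times.

\begin{proposition}
  \label{prop:linear}
  Let $(Q,V)$ solve~\eqref{eq:linear} and let $U$ solve $\partial_Z U = \nu \, \partial_y^2 U + \delta \, \partial_y^3 U + \beta_o \, g$ with $U(0,\cdot) = h$. Then, as $\eps \to 0$,
  \[
    \sup_{s \in \R, \; x \in [0,\ell]} \big(|Q - [U]| + |V - [U]|\big) \to 0 \qquad \mbox{ in probability.}
  \]
\end{proposition}

Its proof requires four lemmas. We use the Fourier representation $Q = \int e^{-i\omega s} \hat Q \dd\omega$, and similarly in $y$ for $h$, $g$ and $U$. Split the solution into right and left going waves:
\begin{equation}
  \label{eq:split}
  \frac{\hat Q + \hat V}{2} = e^{i\omega\theta} f_1 \,, \qquad \frac{\hat Q - \hat V}{2} = e^{-i\omega\theta} f_2 \,.
\end{equation}
Since $\theta' = 1 + (a-1)/2$, problem~\eqref{eq:linear} reads
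\begin{equation}
  \label{eq:f}
  \partial_x f = \frac{i\omega}{2} (a-1)
  \begin{pmatrix} 0 & e^{-2i\omega\theta} \\ -e^{2i\omega\theta} & 0 \end{pmatrix} f
  + \frac{\mu \, b \, \hat g}{2} \begin{pmatrix} 1 \\ -e^{2i\omega\theta} \end{pmatrix} ,
\end{equation}
with $f_1 - f_2 = \hat h$ at $x=0$ and $f_2 = 0$ at $x = \ell$. We view $f$ as a function of $Z = \mu x \in [0,\Lambda]$. Call $Y^\eps_\omega(Z)$ the fundamental matrix of the homogeneous part of~\eqref{eq:f}, with $Y^\eps_\omega(0) = I$. By the form of the equation,
\begin{equation}
  \label{eq:SU}
  Y_{22} = \overline{Y_{11}} \,, \qquad Y_{12} = \overline{Y_{21}} \,, \qquad |Y_{22}|^2 - |Y_{21}|^2 = 1 \,,
\end{equation}
and $|f_1|^2 - |f_2|^2$ is constant along the solutions to the homogeneous equation.

\paragraph{The Propagators.} We first show that fast phases average out.

\begin{lemma}
  \label{lem:phase}
  Let $w$ be a function on $[0,m_*]$, possibly depending on $\eps$, with $|w| \leq C$. Fix $\lambda \in \R$. Then, uniformly in $Z \in [0,\Lambda]$ and in probability,
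  \[
    \eps\mu \sum_{n < Z/(\eps\mu)} w(m_n) \, e^{i\lambda\eps\Theta(n)} - Z \, \mathbf{1}_{\{\lambda = 0\}} \, \E\, w(m_0) \to 0 \,.
  \]
\end{lemma}

\begin{proof}
  The factor $e_n = e^{i\lambda\eps\Theta(n)}$ depends only on $m_0, \ldots, m_{n-1}$. Hence $\eps\mu \sum (w(m_n) - \E\, w(m_0)) \, e_n$ is a martingale, and by Doob's inequality its supremum is $O(\sqrt{\eps\mu})$ in $\mathbf{L}^2$. It remains to treat $w \equiv 1$ and $\lambda \neq 0$. By~\eqref{eq:Theta},
  \[
    e_{n+1} - e_n = i\lambda\eps \, (1 + \varrho\,\xi_n/2) \, e_n + O(\eps^2) \,.
  \]
  Summing, we get $\eps\mu \sum (1+\varrho\,\xi_n/2) \, e_n = O(\mu+\eps)$. The part containing $\xi_n$ is negligible by the first step.
\end{proof}

Let $J = \mathrm{diag}(1,-1)$. Let $W$ be a complex Brownian motion with $\E |W(Z)|^2 = 8\nu Z$ and $\E\, W(Z)^2 = 0$. Consider the It\^o equation
\begin{equation}
  \label{eq:SDE}
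  \mathrm{d} Y = \frac{i\omega}{2} \begin{pmatrix} 0 & \mathrm{d}\overline W \\ -\mathrm{d} W & 0 \end{pmatrix} Y
  + \left(\nu\omega^2 I + i\delta\omega^3 J\right) Y \dd Z \,, \qquad Y(0) = I \,.
\end{equation}

\begin{lemma}
  \label{lem:prop}
  For all $\Omega > 0$ and $q \geq 2$, $\E \sup_Z |Y^\eps_\omega(Z)|^q$ is bounded uniformly in $\eps$ and in $|\omega| \leq \Omega$. If $\omega_1, \ldots, \omega_j$ are positive and distinct, then $Y^\eps_{\omega_1}, \ldots, Y^\eps_{\omega_j}$ converge jointly in law in $\mathbf{C}^0([0,\Lambda])$ to \emph{independent} solutions to~\eqref{eq:SDE} with these frequencies.
\end{lemma}

\begin{proof}
  Set $k = \eps\omega$, $N = \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right)$ and $E = J+N$, so that $E^2 = 0$. Without sources, the vector $(\hat Q + \hat V, \hat Q - \hat V)$ solves $\partial_z X = ik \left(J + \frac{a-1}{2} E\right) X$. Call $G_g$ and $G_l$ the values of $J + \frac{a-1}{2}E$ in the gas and in the liquid. Then $G_g - G_l = \varrho E/2$ and $\alpha G_l + (1-\alpha) G_g = J$. The propagator across a cell with a droplet of mass $m = \alpha - \xi$ is
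  \begin{equation}
    \label{eq:cell}
    M(\xi) = e^{ik\alpha G_l} \left(e^{-ik\xi G_l} \, e^{ik\xi G_g}\right) e^{ik(1-\alpha) G_g} \,.
  \end{equation}

  Consider first $\xi = 0$. We have $M(0) = I + ik\,(J + O(k))$ and $\det M(0) = 1$. An expansion of the two exponentials gives
  \[
    \mathrm{tr} \, M(0) = 2 - k^2 + \left(\tfrac{1}{12} - 2\delta_\kappa\right) k^4 + O(k^6) \,, \qquad
    \delta_\kappa = \frac{\varrho^2 \alpha^2 (1-\alpha)^2}{24} \,.
  \]
  Since $J$ has simple eigenvalues, there is a deterministic matrix $P = I + O(k)$ such that
  \[
    P^{-1} M(0) \, P = e^{iKJ} \,, \qquad K = k + \delta_\kappa \, k^3 + O(k^5) \,.
  \]

  Let $u = k\varrho\,\xi/2$. Since $E^2=0$, the middle factor in~\eqref{eq:cell} equals
  \[
    I + iuE + \tfrac12 \, k^2\xi^2 \, [G_l,G_g] + O(|k\xi|^3) \,,
  \]
  and the commutator $[G_l,G_g] = \frac{\varrho}{2} [J,N]$ is off--diagonal. The matrix $P^{-1}M(\xi)P$ is the product of $e^{iKJ}$ and of this factor conjugated by $e^{ik(1-\alpha)G_g}P = I + O(k)$. Moreover,
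  \[
    e^{-iuJ} (I + iuE) = I + iuN + \tfrac12 u^2 I + u^2 JN + O(|u|^3) \,,
  \]
  with $JN$ off--diagonal. Therefore, $H(\xi) = e^{-i(k+u)J} P^{-1} M(\xi) P$ satisfies
  \begin{equation}
    \label{eq:H}
    H(\xi) = I + iuN + \tfrac12 u^2 I + i\delta_\kappa k^3 J + k^2\xi^2 B_1 + k^2 \xi \, B_2 + O(|k|^3\xi^2 + k^4) \,,
  \end{equation}
  where $B_1, B_2$ are bounded and deterministic, and $B_1$ is off--diagonal.

  Define $\widetilde Y_n = e^{-ik\Theta(n)J} P^{-1} M(\xi_{n-1}) \cdots M(\xi_0) \, P$. For $Z/(\eps\mu) \in [n,n+1]$,
  \[
    Y^\eps_\omega(Z) = (I + O(\eps)) \, \widetilde Y_n \, (I + O(\eps)) \,,
  \]
  so that it suffices to study $\widetilde Y_n$. By~\eqref{eq:Theta},
  \[
    \widetilde Y_{n+1} - \widetilde Y_n = \Delta_n \widetilde Y_n \,, \qquad
    \Delta_n = e^{-ik\Theta(n)J} \left(H(\xi_n) - I\right) e^{ik\Theta(n)J} \,.
  \]
  The conjugation multiplies the off--diagonal entries by $e^{\mp 2ik\Theta(n)}$. Write $\Delta_n = \Delta_n' + \Delta_n''$, where $\Delta_n''$ is the expectation of $\Delta_n$ given $m_0, \ldots, m_{n-1}$. Recall that $\eps\mu = \eps^2\sigma^2 + \eps^3$. By~\eqref{eq:H}, $|\Delta_n'| \leq C\eps$, the conditional variance of $\Delta_n'$ is $O(\eps\mu)$, and $|\Delta_n''| \leq C \eps\mu$. There are $O(1/(\eps\mu))$ cells, so the moment bound follows from the Burkholder--Rosenthal inequality and Gronwall's lemma.

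  We now sum over $n < Z/(\eps\mu)$. In $\sum \Delta_n''$, the terms $\frac12 u^2 I$ and $i\delta_\kappa k^3 J$ converge to $\nu\omega^2 Z I$ and $i\delta\omega^3 Z J$ by~\eqref{eq:regime}. The term with $B_1$ vanishes in the limit by Lemma~\ref{lem:phase}, the term with $B_2$ is absent, and the remainder is $O(\eps)$. In $\sum \Delta_n'$, all terms but $iuN$ have total variance $O(\eps^2)$. The term $iuN$ gives
  \[
    \frac{i\omega}{2} \begin{pmatrix} 0 & \overline{W^\eps_\omega} \\ -W^\eps_\omega & 0 \end{pmatrix} ,
    \qquad
    W^\eps_\omega(Z) = \eps\varrho \sum_{n<Z/(\eps\mu)} \xi_n \, e^{2i\omega\eps\Theta(n)} \,.
  \]
  For $\omega,\omega'>0$, Lemma~\ref{lem:phase} shows that the predictable bracket of $W^\eps_\omega$ and $W^\eps_{\omega'}$ tends to $0$. That of $W^\eps_\omega$ and $\overline{W^\eps_{\omega'}}$ tends to $8\nu Z$ if $\omega=\omega'$, and to $0$ otherwise. The jumps are $O(\eps)$. By the martingale central limit theorem~\cite[Chapter~7, Theorem~1.4]{EK}, the $W^\eps_{\omega_i}$ converge jointly to independent copies of $W$.

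  Finally, we use~\cite[Theorem~5.4]{KP} in the following form. Let semimartingales $X^\eps$ be sums of martingales with bounded expected brackets and of processes with bounded expected variations. If $X^\eps$ converges in law to a continuous $X$, then the solutions to $\mathrm{d}Y = \mathrm{d}X^\eps \, Y_-$ converge in law to the solution to the It\^o equation $\mathrm{d}Y = \mathrm{d}X \, Y$. Applied to the block diagonal system for the $j$ frequencies, this completes the proof.
\end{proof}

Let $Y$ solve~\eqref{eq:SDE}; it satisfies~\eqref{eq:SU}. We call \emph{free} a function of the form $Z \mapsto Y(Z)\,f_o$, with $f_o \in \mathbb{C}^2$. For $Z' \in [0,\Lambda]$, let $\Gamma(\cdot,Z')$ be free on both sides of $Z'$, with jump $(1,0)$ at $Z'$, with $\Gamma_1 = \Gamma_2$ at $Z=0$ and $\Gamma_2 = 0$ at $Z = \Lambda$. Solving for the value at $Z=0$ requires only a division by $Y_{21}(\Lambda) + Y_{22}(\Lambda)$, and by~\eqref{eq:SU}
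\begin{equation}
  \label{eq:denominator}
  |Y_{21} + Y_{22}|^{-1} \leq |Y_{21}| + |Y_{22}| \,.
\end{equation}
Hence $\Gamma$ is well defined and is bounded by a polynomial in $\sup |Y|$.

\begin{lemma}
  \label{lem:mean}
  For $Z < Z'$, $\E\,\Gamma(Z,Z') = 0$. For $Z>Z'$,
  $\E\,\Gamma(Z,Z') = \big(e^{(-\nu\omega^2 + i\delta\omega^3)(Z-Z')}, \, 0\big)$.
\end{lemma}

\begin{proof}
  Let $\psi^+$ be free on $[Z',\Lambda]$, with $\psi^+_1(Z') = 1$ and $\psi^+_2(\Lambda) = 0$. Let $\psi^-$ be free on $[0,Z']$, with $\psi^-_2(Z') = 1$ and $\psi^-_1(0) = \psi^-_2(0)$. Set $R^+ = \psi^+_2(Z')$ and $R^- = \psi_1^-(Z')$. The conservation of $|\psi_1|^2 - |\psi_2|^2$ shows that these objects exist, with $|R^+| < 1 = |R^-|$. Then,
  \[
    \Gamma = \frac{\psi^+}{1 - R^+R^-} \quad \mbox{for } Z>Z' \,, \qquad
    \Gamma = \frac{R^+ \, \psi^-}{1 - R^+R^-} \quad \mbox{for } Z<Z' \,.
  \]
  Multiplying the increments of $W$ on an interval by $e^{i\phi}$ preserves the law of $W$ and conjugates the propagators on that interval by $\mathrm{diag}(1,e^{i\phi})$. Do this on $[Z',\Lambda]$. Then $\psi_2^+$ and $R^+$ are multiplied by $e^{i\phi}$, while $\psi_1^+$ and $\psi^-$ are unchanged. Expanding the geometric series and averaging in $\phi$, we obtain $\E\,\Gamma = 0$ for $Z<Z'$ and $\E\,\Gamma = (\E\,\psi_1^+(Z), 0)$ for $Z>Z'$.

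  Call $X = Y(Z)Y(Z')^{-1}$ and $R = \psi_2^+(Z)/\psi_1^+(Z)$, so that $|R|<1$. From $\psi^+(Z') = X^{-1}\psi^+(Z)$ we get $\psi_1^+(Z) = 1/(X_{22} - X_{12} R)$. A rotation of the increments on $[Z,\Lambda]$ multiplies $R$ by $e^{i\phi}$ and leaves $X$ unchanged. Since $|X_{12}| < |X_{22}|$, averaging again gives $\E\,\psi_1^+(Z) = \E\,(1/X_{22})$. The bracket of $W$ with itself vanishes, so that by It\^o's formula
  \[
    \mathrm{d} \, \frac{1}{X_{22}} = (-\nu\omega^2 + i\delta\omega^3) \, \frac{1}{X_{22}} \dd Z + \frac{i\omega}{2} \, \frac{X_{12}}{X_{22}^2} \dd W \,.
  \]
  The last integrand is bounded, and taking expectations completes the proof.
\end{proof}

\paragraph{The Coda.} The next lemma excludes refocusing at all times at once.

\begin{lemma}
  \label{lem:vdC}
  Let $u^\eps$ be random functions on $\R$, vanishing outside $\left]0,\Omega\right[$, with $\sup_{\eps,\omega} \E |u^\eps(\omega)|^8 < +\infty$. Assume that the values of $u^\eps$ at any four distinct points converge jointly in law to independent random variables with zero mean. Then
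  \[
    \E \, \sup_{y \in \R} \left|\int e^{-i\omega y} \, u^\eps(\omega) \dd\omega\right|^2 \to 0 \,.
  \]
\end{lemma}

\begin{proof}
  For $r \neq 0$, let $\mathcal{C}^\eps(r) = \int u^\eps(\omega+r) \, \overline{u^\eps(\omega)} \dd\omega$. Then
  \[
    \E |\mathcal{C}^\eps(r)|^2 = \iint \E \left[u^\eps(\omega+r) \, \overline{u^\eps(\omega)} \; \overline{u^\eps(\omega'+r)} \, u^\eps(\omega')\right] \dd\omega \dd\omega' \,.
  \]
  For a.e.~$(\omega,\omega')$ the four points are distinct, and the integrand tends to $0$ by uniform integrability. By dominated convergence, $\E |\mathcal{C}^\eps(r)|^2 \to 0$.

  Fix an integer $n \geq 2$. For every $y$,
  \[
    \int e^{-i\omega y} \, u^\eps(\omega) \dd\omega = \int_{-1}^\Omega e^{-i\omega y} \, \frac1n \sum_{j=1}^n e^{-ijy/n} \, u^\eps(\omega + j/n) \dd\omega \,.
  \]
  By the Cauchy--Schwarz inequality, the squared modulus of this integral is at most
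  \[
    (\Omega+1) \left(\frac1n \int |u^\eps|^2 \dd\omega + \max_{0<j<n} |\mathcal{C}^\eps(j/n)|\right) ,
  \]
  which does not depend on $y$. Take expectations, let $\eps \to 0$ and then $n \to +\infty$.
\end{proof}

\begin{proofof}{Proposition~\ref{prop:linear}}
  Convolve $h$ and $g$ in $y$ with an approximate identity whose Fourier transform is smooth and compactly supported. The errors tend to $0$ in the norm $N_2$, and the corresponding error in $U$ tends to $0$ uniformly. By Lemma~\ref{lem:energy}, we may thus assume that $\hat h$ and $\hat g(Z,\cdot)$ are supported in $[-\Omega,\Omega]$.

  The solution to~\eqref{eq:f} is
  \[
    f^\eps(Z,\omega) = Y^\eps_\omega(Z) \left(f^\eps(0,\omega) + \int_0^Z (Y^\eps_\omega)^{-1} \dd\Sigma^\eps_\omega\right) ,
    \qquad
    \Sigma^\eps_\omega(Z) = \int_0^Z \frac{b \, \hat g}{2} \begin{pmatrix} 1 \\ -e^{2i\omega\theta} \end{pmatrix} \dd Z' \,,
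  \]
  where $f^\eps(0,\omega)$ is determined by the boundary conditions. By~\eqref{eq:denominator}, $f^\eps$ exists for every real $\omega$ and is bounded by a polynomial in $\sup_Z |Y^\eps_\omega|$. So, all the moments of $\sup_Z |f^\eps(Z,\omega)|$ are bounded, uniformly in $\eps$ and $\omega$. Moreover, $f^\eps$ is smooth and compactly supported in $\omega$. Its inverse Fourier transform decays as $s \to -\infty$ and hence gives, through~\eqref{eq:split}, the solution to~\eqref{eq:linear}.

  The functions $\Sigma^\eps_\omega$ are uniformly Lipschitz. For $\omega>0$, Lemma~\ref{lem:phase} and an integration by parts show that they converge uniformly, in probability, to $(\beta_o \int_0^Z \hat g, \, 0)$. On uniformly Lipschitz $\Sigma$, the map $(Y,\Sigma) \mapsto f$ is continuous for the uniform topologies. By Lemma~\ref{lem:prop}, at finitely many distinct positive frequencies the processes $f^\eps(\cdot,\omega)$ converge jointly in law in $\mathbf{C}^0([0,\Lambda])$ to independent processes
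  \[
    f(Z,\omega) = \hat h(\omega) \, \Gamma(Z,0) + \beta_o \int_0^\Lambda \Gamma(Z,Z') \, \hat g(Z',\omega) \dd Z' \,.
  \]
  By Lemma~\ref{lem:mean}, $\E f(Z,\omega) = (\hat U(Z,\omega), 0)$.

  Let $u^\eps(Z,\omega) = f^\eps(Z,\omega) - (\hat U(Z,\omega),0)$. For each fixed $Z$, Lemma~\ref{lem:vdC} applies to both components of $u^\eps(Z,\cdot)$, restricted to $\left]0,\Omega\right[$. The convergence in law in $\mathbf{C}^0([0,\Lambda])$ and the moment bounds also give
  \[
    \lim_{r \to 0} \, \limsup_{\eps \to 0} \, \E \int_0^\Omega \sup_{|Z-Z'| \leq r} |u^\eps(Z,\omega) - u^\eps(Z',\omega)| \dd\omega = 0 \,.
  \]
  Using a finite grid in $Z$, we conclude that
  \[
    \sup_{Z \in [0,\Lambda]} \, \sup_{y \in \R} \left|\int_0^\Omega e^{-i\omega y} \, u^\eps(Z,\omega) \dd\omega\right| \to 0 \qquad \mbox{ in probability.}
  \]
  Since all data are real, \eqref{eq:split} gives
  \[
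    \frac{Q+V}{2} - [U] = 2 \, \mathrm{Re} \int_0^\Omega e^{-i\omega(s-\theta)} u_1^\eps \dd\omega \,, \qquad
    \frac{Q-V}{2} = 2 \, \mathrm{Re} \int_0^\Omega e^{-i\omega(s+\theta)} u_2^\eps \dd\omega \,,
  \]
  completing the proof.
\end{proofof}

\paragraph{Nonlinear Estimates.} From now on, $h$ is as in~\eqref{eq:data} and $U$ solves~\eqref{eq:KdVB}. Call $(\bar Q,\bar V)$ the solution to~\eqref{eq:linear} with $g = U \, \partial_y U$. This approximate solution contains both the front and the coda. Define
\[
  \eta_\eps = \sup_{s,x} \left(|\bar Q - [U]| + |\bar V - [U]| + |\bar Q_s - [\partial_y U]|\right) .
\]
By Proposition~\ref{prop:linear}, applied to $(h,g)$ and to $(h',\partial_y g)$, we have $\eta_\eps \to 0$ in probability. The next statement is deterministic.

\begin{proposition}
  \label{prop:nonlinear}
  There is a constant $C$ such that for every $\eta>0$ there exists $\eta'>0$ with the following property. If $\eps \leq \eta'$ and $\eta_\eps \leq \eta'$, then~\eqref{eq:scaled} has a solution for $s \leq S/\mu$, bounded by $C$ together with its first derivatives, and $|Q - \bar Q| + |V - \bar V| \leq \eta$.
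\end{proposition}

\begin{proof}
  For fixed $\eps$ and $\kappa>0$, problem~\eqref{eq:scaled} is a strictly hyperbolic system on finitely many intervals, coupled by the continuity of $Q$ and $V$ at noncharacteristic interfaces. The data are compatible to all orders. By the classical theory~\cite{LiYu}, it has a continuous solution, smooth in each layer, which persists as long as $|\mu Q| \leq 1/C$ and the first derivatives stay bounded. The derivatives in $s$ of all orders are continuous across the interfaces.

  By Lemma~\ref{lem:energy}, there is a deterministic constant $K$ with $|\bar Q| + |\bar Q_s| \leq K-1$. Assume that the solution exists up to a time $s_* \leq S/\mu$, with
  \begin{equation}
    \label{eq:boot}
    |Q| + |Q_s| \leq K \qquad \mbox{ for } s \leq s_* \,.
  \end{equation}
  We show that this bound can be improved, with constants independent of $s_*$. Write $A$, $A'$, $A''$ for $A$ and its derivatives in $q$ at $(x,\mu Q)$.

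  \emph{Step 1: two derivatives are bounded.} Differentiating~\eqref{eq:scaled} in $s$ gives
  \begin{align*}
    A \, Q_{ss} + V_{sx} & = - \mu A' Q_s^2 \,, \\
    A \, Q_{sss} + V_{ssx} & = - 3\mu A' Q_s Q_{ss} - \mu^2 A'' Q_s^3 \,.
  \end{align*}
  By~\eqref{eq:A} and~\eqref{eq:boot}, the right hand sides are at most $C\mu \, a \, (|Q_s| + |Q_{ss}|)$, and $|\partial_s A| \leq C\mu a$. Subtract $h\varphi$ from $V$ as in~\eqref{eq:lift} and set
  \[
    \mathcal{E}^2 = \sum_{j=0}^2 \int_0^\ell \left(A \, (\partial_s^j Q)^2 + \big(\partial_s^j (V - h\varphi)\big)^2\right) \dd x \,.
  \]
  All boundary and interface terms vanish, so that $\mathcal{E}' \leq C\mu\,\mathcal{E} + C \sum_{j \leq 3} |h^{(j)}|$. Since $\mu s_* \leq S$,
  \begin{equation}
    \label{eq:H2}
    \sum_{j=0}^2 \norm{\partial_s^j (Q,V)(s)} \leq C \qquad \mbox{ for } s \leq s_* \,.
  \end{equation}
  By~\eqref{eq:sobolev} and the equations, $V$, $V_s$, $Q_x$ and $V_x$ are bounded by $C$.

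  \emph{Step 2: the residual is small.} By~\eqref{eq:A} and~\eqref{eq:linear},
  \[
    \mathcal{R} := A(x,\mu\bar Q) \, \bar Q_s + \bar V_x
    = - \mu \, b \, \Big( (\bar Q - [U]) \, \bar Q_s + [U] \, (\bar Q_s - [\partial_y U]) \Big) + O(\mu^2 a \, |\bar Q_s|) \,.
  \]
  In each product, one factor is at most $\eta_\eps$ and the other is bounded in $\mathbf{L}^2(a \dd x)$. Hence,
  \[
    \left(\int_0^\ell \mathcal{R}^2 / a \dd x\right)^{1/2} \leq C\mu \, (\eta_\eps + \mu) \,.
  \]

  \emph{Step 3: the difference is small.} The pair $D = (D_1,D_2) = (Q - \bar Q, V - \bar V)$ solves
  \[
    A \, \partial_s D_1 + \partial_x D_2 = - \mathcal{R} - \left(A(x,\mu Q) - A(x,\mu\bar Q)\right) \bar Q_s \,, \qquad
    \partial_s D_2 + \partial_x D_1 = 0 \,,
  \]
  with $D_2 = 0$ at $x=0$ and $D_1 = D_2$ at $x = \ell$. The last term in the first equation is at most $C\mu\,a\,|D_1|$. By Lemma~\ref{lem:energy}, $\norm{D(s)} \leq C\mu$ for $s \leq 0$. The energy estimate with weight $A$ and Gronwall's lemma yield
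  \[
    \sup_{s \leq s_*} \norm{D(s)} \leq C \, (\eta_\eps + \mu) \,.
  \]
  By~\eqref{eq:H2} and Lemma~\ref{lem:energy}, $\norm{\partial_s^2 D} \leq C$ on $\left]-\infty,s_*\right]$. Landau's inequality on this half line gives $\norm{\partial_s D} \leq C (\eta_\eps+\mu)^{1/2}$. The functions $\partial_x D_1 = -\partial_s D_2$, $\partial_x \partial_s D_1 = -\partial_s^2 D_2$ and $\partial_x D_2$ are bounded in $\mathbf{L}^2$. Therefore, by~\eqref{eq:sobolev},
  \[
    \sup \left(|D_1| + |\partial_s D_1| + |D_2|\right)^2 \leq C \left(\frac{\eta_\eps + \mu}{r} + r\right)
    \qquad \mbox{ for all } r \in [4\eps,1] \,.
  \]
  Choose first $r$ and then $\eta'$ so small that the right hand side is below $\min\{\eta^2, 1/4\}$. Then~\eqref{eq:boot} holds with $K - 1/2$ in place of $K$. By Step~1 and the continuation criterion, the solution and these bounds extend up to $s = S/\mu$.
\end{proof}

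\begin{proofof}{Theorem~\ref{thm:main}}
  If $\kappa>0$, existence, the Lipschitz bound and~\eqref{eq:main} follow from Proposition~\ref{prop:nonlinear}, since $\eta_\eps \to 0$ in probability.

  Consider now those $\eps$ for which $\kappa = 0$; if they accumulate at $0$, then $\kappa_o=0$. The case just proved applies to every choice of $\kappa' = \kappa'(\eps) \in \left]0,\eps\right]$. Hence, there is $\pi_\eps \to 0$ such that, for each $\kappa' \in \left]0,\eps\right]$, these three conclusions hold for $\kappa'$ on an event of probability at least $1-\pi_\eps$. Fix $\eps$ and a sequence $\kappa'_j \to 0$. With probability at least $1-\pi_\eps$, infinitely many of the corresponding events occur. The corresponding solutions are uniformly Lipschitz, while $c$, $\Theta$ and $\T_\kappa$ are continuous in $\kappa$. By Ascoli's theorem, a subsequence converges locally uniformly to a strong solution for $\kappa = 0$ satisfying the same bounds.

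  Uniqueness follows from the relative energy method~\cite{Dafermos}, for any $\kappa \in [0,1]$. Let $(p,v)$ be a weak entropy solution and $(p^*,v^*)$ the strong one. The quantity
  \[
    e = \frac{(v-v^*)^2}{2} - \int_{p^*}^p (q-p^*) \, \partial_p\T_\kappa(z,q) \dd q
  \]
  is comparable to $(v-v^*)^2 + a\,(p-p^*)^2$. Since $(p^*,v^*)$ is Lipschitz across the interfaces, it can be used as a test function, and
  \[
    \partial_t e + \partial_z \big((p-p^*)(v-v^*)\big)
    \leq \partial_t p^* \, \big(\T_\kappa(z,p) - \T_\kappa(z,p^*) - \partial_p\T_\kappa(z,p^*) \, (p-p^*)\big)
    \leq C' e \,,
  \]
  with $C'$ depending on the two solutions. Multiply by the integrable weight $\exp(-\int_0^z a)$ and integrate in $z$. The flux vanishes at $z=0$ and $a \, |p-p^*| \, |v-v^*| \leq C'e$, so that $e \equiv 0$ by Gronwall's lemma. Thus $v=v^*$ everywhere and $p=p^*$ in the gas. The second equation in~\eqref{eq:system} gives $\partial_z (p-p^*) = 0$, whence $p=p^*$ also in the liquid.
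\end{proofof}

\begin{proofof}{Corollary~\ref{cor:entropy}}
  Here $\zeta=1$, so that $\nu>0$ and $\delta=0$. Fix $\lambda \geq 1$ and apply Theorem~\ref{thm:main} to $\lambda h$. Call $U^\lambda$ the corresponding solution to~\eqref{eq:KdVB}. As $\eps \to 0$, the function $(p-\bar p)/(\lambda\mu)$ converges in probability, locally uniformly in $\left]0,+\infty\right[ \times \R$, to $u^\lambda(Z,y) = U^\lambda(Z/\lambda, y)/\lambda$. This limit solves
  \[
    \partial_Z u^\lambda = \frac{\nu}{\lambda} \, \partial_y^2 u^\lambda + \beta \, u^\lambda \, \partial_y u^\lambda \,, \qquad u^\lambda(0,\cdot) = h \,.
  \]
  As $\lambda \to +\infty$, $u^\lambda$ converges in $\mathbf{L}^1_{\rm loc}$ to the entropy solution $u$, see~\cite{Dafermos}. A diagonal choice of $\lambda(\eps)$, along which also $L \to +\infty$, completes the proof.
\end{proofof}

\end{document}
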